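# Cluster structures on monomial bialgebras and the quantum Gelfand–Kirillov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all twisted tensor powers of the algebra of quantum matrices are quantum generalized upper cluster algebras. For simple groups of types $B_r$ ($r\ge3$), $D_r$ ($r\ge4$), $E$ and $F_4$, we prove that the twisted tensor powers admit no structure of this kind. The same obstruction disproves the quantum Gelfand–Kirillov conjecture for $U_q(\mathfrak g)$ in these types.

## 1. Introduction

An R-matrix determines a quantized coordinate algebra, and much of the structure of such an algebra is visible in cluster coordinates [BZ, GLS1, GY]. Berenstein, Greenstein and Li [BGL] twist tensor powers of a co-quasi-triangular bialgebra by monomials in its R-matrix, and expect the resulting algebras to carry quantum cluster-like structures. In the present work we confirm this for quantum matrices and show that it fails for most simple groups.

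Let $\mathbb K$ be the algebraic closure of $\mathbb C(q)$, and let $m,n\ge2$. The $n$th twisted tensor power $A$ of $\mathcal O_q(\mathrm{Mat}_m)$ is generated by the entries of $m\times m$ matrices $X^{(1)},\dots,X^{(n)}$. The relations are
$$q^{\delta_{ii'}}X^{(t)}_{i'j'}X^{(s)}_{ij}+(q-q^{-1})[i<i']X^{(t)}_{ij'}X^{(s)}_{i'j}
=q^{\delta_{jj'}}X^{(s)}_{ij}X^{(t)}_{i'j'}+(q-q^{-1})[j>j']X^{(s)}_{ij'}X^{(t)}_{i'j}\tag{1.1}$$
for $s\le t$, where a bracket is $1$ if its condition holds and $0$ otherwise. There is one such algebra in [BGL] for each $w\in S_n$, but they are all isomorphic (Remark 2.3).

**Main Theorem 1.1.** *The algebra $A$ is a quantum generalized upper cluster algebra with non-inverted frozen variables. More precisely, there is a seed of $nm^2$ variables with the following properties.*

*(a) All variables of all seeds obtained from it by mutations lie in $A$, and $A$ is the intersection of the Laurent rings of these seeds.*

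*(b) The frozen variables are $2(m-1)$ corner minors and $(n-1)m+1$ central elements, which quantize the coefficients of the polynomials $\det(X^{(s)}+zX^{(s+1)})$.*

*(c) In each seed, $n-1$ exchange relations have $m+1$ terms, with these central elements as coefficients. All the others are binomial.*

For $n=1$ the quantum cluster structure is due to Geiss, Leclerc and Schröer [GLS1] and to Goodearl and Yakimov [GY]. For $n=2$ and $q=1$ one obtains the Drinfeld double of $GL_m$, on which Gekhtman, Shapiro and Vainshtein found generalized cluster structures [GSV1, GSV2]. Our initial variables are modelled on their staircase minors, written as Fock–Goncharov invariants of triples of flags [FG]. The quantum cluster realizations of [SS, GS] concern Weyl group covers, on which eigenvalues of monodromies are single valued. We are not aware of an earlier quantum cluster structure on $A$ itself for $n\ge2$.

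Such a structure need not exist for other groups. A *quantum torus* over a field $Z\supset\mathbb K$ is a $Z$-algebra with generators $x_i^{\pm1}$ and relations $x_ix_j=q_{ij}x_jx_i$, where $q_{ij}\in\mathbb K^\times$. In the next two theorems, $G$ is a simply connected simple group, **not of type $A_r$, $C_r$ or $G_2$**, with Lie algebra $\mathfrak g$.

**Main Theorem 1.2.** *For $n\ge2$, the skew field of fractions of the twisted tensor power $\mathcal O_q(G)^{\otimes n}$ is not $\mathbb K$-isomorphic to that of a quantum torus whose parameters are powers of $q$. In particular, this algebra has no quantum cluster structure, ordinary or generalized. Its classical limit has no log-canonical birational coordinates.*

The quantum Gelfand–Kirillov conjecture (see [AD, FH]) predicts that $U_q(\mathfrak g)$ has the skew field of fractions of a quantum torus over a purely transcendental extension of the ground field. It has been proved in type $A$ [FM, FH].

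**Main Theorem 1.3.** *Let $U_q(\mathfrak g)$ be defined using any lattice between the root lattice and the weight lattice. Its skew field of fractions is not $\mathbb K$-isomorphic to that of any quantum torus.*

Both theorems use the following result.

**Theorem 1.4** ([CKPR, Theorem 0.2]). *For $G$ as above, $\mathbb C(G)$ is not stably rational over the field $\mathbb C(G)^G$ of class functions.*

Premet [P] used the Lie algebra version of Theorem 1.4, with reduction modulo $p$, to disprove the classical Gelfand–Kirillov conjecture. Our argument specializes directly at $q=1$. It leaves the following open.

**Question 1.5.** Do the twisted tensor powers in types $C_r$ ($r\ge2$) and $G_2$ admit quantum generalized cluster structures?

To prove Theorem 1.1 we construct one quantum torus containing $A$, and then read off the exchange relations from the divisors of its coordinates. This follows the blow-up picture of [GHK], the upper bounds of [BFZ, BZ] and the dimension count of [GLS2].

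## 2. Preliminaries

### 2.1. General notation

Fix a valuation $\nu$ on $\mathbb K$ extending the $(q-1)$-adic one. Let $\mathcal O$ be its ring and let $\hbar=q-1$. Roots of $q$ are chosen to reduce to $1$.

A *quantization* of a Poisson domain $A_0$ is an Ore domain $A$ with a free $\mathcal O$-form $A_{\mathcal O}$, commutative modulo $\hbar$, whose reduction is $A_0$. Then $\nu$ extends to the skew field $\operatorname{Fr}A$, with the same value group and with residue field $\operatorname{Fr}A_0$. We write $\bar a$ for the reduction of $a$, so that $\{\bar a,\bar b\}$ is the reduction of $(ab-ba)/\hbar$. Every finite-dimensional subspace of $\operatorname{Fr}A$ has a reduction of the same dimension.

### 2.2. Twisted tensor powers

As a vector space, the algebra (1.1) is $\mathcal O_q(\mathrm{Mat}_m)^{\otimes n}$ [BGL]. It quantizes $A_0=\mathbb C[\mathrm{Mat}_m^n]$. The *weight* of a monomial records its degrees in each row, in each column and in each of the $n$ matrices.

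**Lemma 2.1.** *The algebra $A$ is a noetherian domain. If $ab=\gamma ba\ne0$ with $a,b\in A$ and $\gamma\in\mathbb K$, then $\gamma\in q^{\mathbb Z}$.*

*Proof.* Give $X^{(s)}_{ij}$ the degree $Ns(i-j)+ij+N^2$, with $N\gg0$. The terms of (1.1) containing $q-q^{-1}$ have lower degree, except when $s=t$ and they cancel or repeat a main term. So $\operatorname{gr}A$ is a skew polynomial ring with parameters in $q^{\mathbb Z}$. Compare leading monomials. ∎

Two copies of $U_q(\mathfrak{gl}_m)$ act on $A$, on the row and on the column indices, making it a module algebra. Raising operators decrease indices. Each graded piece is semisimple and has the classical character. The *type* of a simple submodule is the pair of its highest weights.

Call a pair $(E,F)$ of submodules *braided* if multiplication $F\otimes E\to A$ equals, up to a nonzero scalar, multiplication $E\otimes F\to A$ composed with the braiding. Here the braiding is the product of the row braiding and the inverse column braiding that occur in (1.1). For a braided pair we have $EF=FE$, and weight vectors $g\in E$, $f\in F$ satisfy
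$$fg+\sum f'g'=\gamma\,gf+\sum g''f'',\qquad\gamma\ne0.\tag{2.1}$$
Here $f'$ and $g'$ come from $f$ and $g$ by row raising and row lowering, respectively. Likewise $g''$ and $f''$ come from $g$ and $f$ by column raising and column lowering. By the hexagon axioms, the property of being braided passes to products in either argument. It also passes to submodules.

Let $A_{\le s}$ and $A_{\ge s}$ be generated by the $X^{(t)}$ with $t\le s$ and $t\ge s$, respectively. Relations (1.1) and (2.1) give the following.

**Lemma 2.2.** *If $E\subset A_{\le s}$ and $F\subset A_{\ge s}$, then $(E,F)$ is braided, with scalar $1$. In any braided pair, a column-highest vector of $E$ and a row-highest vector of $F$ commute up to a power of $q$.*

The same holds in the subalgebra generated by the first $m-1$ rows of the matrices, with $\mathfrak{gl}_{m-1}$ acting on rows.

**Remark 2.3.** In the algebra attached to $w\in S_n$, the relation between factors $s<t$ with $w(s)>w(t)$ uses $R_{21}^{-1}$ in place of $R$. Multiplying it by $R_{21}$ on both sides gives (1.1) with the two matrices exchanged. So renumbering the matrices by $w$ identifies that algebra with $A$. This isomorphism is not the linear permutation of tensor factors, which is the map excluded in [BGL].

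### 2.3. Casimir functions

In this subsection $G$ is $GL_m$ or any simply connected simple group. Give $G^n$ the Poisson structure of [LM, BGL] arising from the standard r-matrix. A maximal torus $H$ acts on $G^n$ by simultaneous left multiplication, preserving the bracket. Let $\mathsf F\subset\mathbb C(G^n)$ be generated by the class functions of the elements $g_s^{-1}g_{s+1}$. It is algebraically closed in $\mathbb C(G^n)$, because conjugacy classes are irreducible.

**Lemma 2.4.** *The field of $H$-invariant rational Casimir functions on $G^n$ is $\mathsf F$.*

*Proof.* Regard the r-matrix as a pair of maps $r_\pm:\mathfrak g\to\mathfrak b_\pm$ with $r_+-r_-=\mathrm{id}$. Let $\xi_s=\mathrm{Ad}_{g_s}\eta_s$ and $\eta_s$ be the gradients of $f$ with respect to left and right translation of $g_s$. For $0\le s\le n$ put
$$a_s=r_-(\xi_1+\dots+\xi_n)+\xi_1+\dots+\xi_s,$$
and define $b_s$ in the same way from the $\eta$'s.

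The $s$th component of the Hamiltonian vector field of $f$ is a fixed multiple of $a_sg_s-g_sb_s$. Thus $f$ is a Casimir exactly when $a_s=\mathrm{Ad}_{g_s}b_s$ for $1\le s\le n$. Equivalently, $a_{s-1}=\mathrm{Ad}_{g_s}b_{s-1}$ for these $s$. Elements of $\mathsf F$ satisfy these equations and are $H$-invariant.

Conversely, let $f$ be an $H$-invariant Casimir. Then $\sum\xi_s$ has no Cartan component. Hence $a_0\in\mathfrak n_-\cap\mathrm{Ad}_{g_1}\mathfrak b_-$, which is zero at a general point. Similarly $a_n=0$. For $0<s<n$, the element $a_s$ is fixed by $\mathrm{Ad}(g_{s+1}g_s^{-1})$. Since $\xi_s=a_s-a_{s-1}$, the differential $df$ lies in the span of the differentials of elements of $\mathsf F$. So $f\in\mathsf F$. ∎

## 3. Cluster background

### 3.1. Seeds

Let $x_i$, $i\in I$, satisfy $x_ix_j=q^{\lambda(e_i,e_j)}x_jx_i$, where $\lambda$ is an integral skew form on $\mathbb Z^I$. Normalize monomials by $x^ux^v=q^{\lambda(u,v)/2}x^{u+v}$, and assume that they are linearly independent. Let $T$ be their span, and let $T^{(i)}$ be the span of the $x^v$ with $v_i=0$.

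A *seed* is such a family, divided into mutable and frozen variables, with the following data for each mutable $k$:

- a vector $b_k\in\mathbb Z^I$ with $\lambda(b_k,e_i)=0$ for $i\ne k$ and $\lambda(b_k,e_k)>0$;
- an integer $d=d_k\ge1$ and rational vectors $\pi_{k,0},\dots,\pi_{k,d}$ in the radical of $\lambda$, supported on frozen indices, with $\pi_{k,0}=\pi_{k,d}=0$.

The vectors $v_{k,j}=[-b_k]_++\frac jd\,b_k+\pi_{k,j}$ are required to be integral. Put
$$P_k=\sum_{j=0}^dx^{v_{k,j}},\qquad x_k'=\sum_{j=0}^dx^{v_{k,j}-e_k}.$$

Mutation at $k$ replaces $x_k$ by $x_k'$ and $b_k$ by $-b_k$, and reverses the order of the $\pi_{k,j}$. For $l\ne k$ it replaces $b_l$ by
$$b_l+\beta\,[\operatorname{sign}(\beta)\,b_k]_+-2\beta e_k,\qquad\beta=(b_l)_k.\tag{3.1}$$
The result is again a seed, as in [BZ]. The *upper cluster algebra* is the intersection, over all seeds obtained by mutations, of the rings of Laurent polynomials that are polynomial in the frozen variables. This is the quantum form of the generalized cluster algebras of [ChS, GSV1]; compare [BCDX].

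We only consider seeds in which each mutable $k$ is of one of two kinds:

1. $d_k=1$ and $b_k$ is primitive.
2. $d_k=d\ge2$ and $\pi_{k,j}=e_{c_j}-(1-\frac jd)e_{c_0}-\frac jde_{c_d}$ for distinct central frozen variables $c_0,\dots,c_d$, where $c_1,\dots,c_{d-1}$ occur in no $b_l$.

Mutation preserves both kinds. In either case $v_{k,j}\ge0$, since its entries are integers greater than $-1$. The reduction $\bar P_k$ is an irreducible Laurent polynomial, being a primitive binomial or of degree one in $c_1$ with unit coefficient.

### 3.2. Charts

Let $A$ be a quantization of a polynomial ring $A_0$, graded with finite-dimensional components. A *chart* is a $q$-commuting family of homogeneous elements $x_i\in A_{\mathcal O}$ such that $A\subset T$ and the $\bar x_i$ are irreducible and algebraically independent. Write $T_0$ and $T_0^{(i)}$ for the reductions of $T$ and $T^{(i)}$. Put
$$A^{(i)}=\{a\in T: x^uax^u\in A\text{ for some }u\ge0\text{ with }u_i=0\},$$
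$$A_0^{(i)}=A_0[\bar x_j^{-1}:j\ne i],\qquad \mathfrak p_i=T_0^{(i)}\cap\bar x_iA_0^{(i)}.$$
Thus $\mathfrak p_i$ is the prime ideal of relations among the other coordinates on the divisor $\bar x_i=0$. An *$i$-eigenvector* is a homogeneous joint eigenvector for conjugation by all $x_j$ with $j\ne i$.

**Lemma 3.1.** *(a) $A^{(i)}$ is spanned by $i$-eigenvectors. It is the ring $\bigcup_u Ax^{-u}$, where $u\ge0$ and $u_i=0$, and its reduction is $A_0^{(i)}$.*

*(b) $A=\bigcap_iA^{(i)}$.*

*(c) If $\mathfrak p_i=0$, then $A^{(i)}=T^{(i)}[x_i]$.*

*Proof.* (a) The space $A^{(i)}$ is a graded $T^{(i)}$-bimodule, and conjugation by each $x_j$ is diagonalizable on $T$. So $A^{(i)}$ is spanned by $i$-eigenvectors. For these, the factors $x^u$ can be moved to either side. The remaining assertions follow.

(b) The intersection is graded and contains $A$. Its reduction lies in $\bigcap_iA_0^{(i)}=A_0$. Compare dimensions of graded components.

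(c) Suppose that the lowest term in $x_i$ of an element of $A^{(i)}$ is $fx_i^{-r}$, with $f\in T^{(i)}$ and $r>0$. Multiplying by $x_i^{r-1}$ and subtracting an element of $T^{(i)}[x_i]$ gives $fx_i^{-1}\in A^{(i)}$. Rescale so that $\nu(f)=0$. Then $0\ne\bar f\in\mathfrak p_i$, a contradiction. ∎

Call a seed *regular* if:

- its variables form a chart, and its exchange relations are homogeneous;
- $\mathfrak p_i=0$ for frozen $i$;
- $x_k'\in A$ and $\mathfrak p_k=(\bar P_k)$ for mutable $k$.

**Proposition 3.2.** *Mutations of a regular seed are regular, and its upper cluster algebra is $A$.*

*Proof.* Fix a mutable $k$.

*Step 1: $A^{(k)}=T^{(k)}[x_k,x_k']$.* Grade $T^{(k)}$ by $\ell(v)=\lambda(v,e_k)$. The *width* of a nonzero element is the difference between its extreme degrees. The numbers $\ell(v_{k,j})$ are distinct, and
$$\{\bar P_k,\bar x_k\}=\bar x_k\sum_j\ell(v_{k,j})\bar x^{v_{k,j}}.\tag{3.2}$$
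Comparing extreme terms shows that the sum is not divisible by $\bar P_k$. Hence it is not divisible by $\bar x_k$, and so $\bar x_k^2\nmid\bar P_k$. Therefore the order along $\bar x_k=0$ of an element of $T_0^{(k)}$ is the multiplicity of $\bar P_k$ in it.

If $\lambda(v,e_i)=0$ for all $i\ne k$, then pairing with $b_k$ gives $v_k=0$. So each $k$-eigenvector involves a single power of $x_k$. It therefore suffices to consider elements $fx_k^{-r}\in A^{(k)}$ with $f\in T^{(k)}$ and $r>0$.

Write $x_k'^{\,r}=f_rx_k^{-r}$. The element $f_r$ has width $r\ell(b_k)$, and its extreme terms are monomials. Subtracting left multiples of $f_r$, we may assume that $f$ is zero or has smaller width. If $f\ne0$, rescale it so that $\nu(f)=0$. Then $\bar P_k^r$ divides $\bar f$, which the widths forbid. This proves the claim. The same argument gives $A_0^{(k)}=T_0^{(k)}[\bar x_k,\bar x_k']$.

*Step 2: the new variables form a chart.* By Step 1, $A$ lies in the new torus, $\bar x_k'$ is prime in $A_0^{(k)}$, and the new ideal $\mathfrak p_k$ is $(\bar P_k)$.

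Let $i\ne k$. Setting $\bar x_i=0$ in $\bar P_k$ gives a nonzero polynomial. If $i$ is mutable, this polynomial is a monomial or $\bar P_k$ itself. Neither is a multiple of $\bar P_i$, since both are homogeneous for $\lambda(\cdot,e_i)$. Hence $\bar x_i\nmid\bar P_k$ in all cases, and $\bar x_k'$ is irreducible in $A_0$.

It also follows that the other coordinates generate the same field of functions on the divisor $\bar x_i=0$ before and after mutation. So the height of $\mathfrak p_i$ does not change.

*Step 3: the new exchange relations.* The $k$th one returns $x_k$. Let $l\ne k$ be mutable, and let $x_l''$ be given by the new $l$th exchange relation. It is $x_l^{-1}$ times a polynomial in elements of $A$, so it lies in $A^{(i)}$ for $i\ne l$.

If $(b_l)_k=0$, then $x_l''=x_l'$. Otherwise $x_k'$ is a polynomial in $x_l$ whose constant term is the monomial $x^u$, with $u=[\operatorname{sign}((b_l)_k)\,b_k]_+-e_k$. Consider the linear map sending $e_k$ to $u$ and fixing the other $e_i$. It intertwines the new and old forms $\lambda$ and fixes the $\pi_{l,j}$. By (3.1), it takes the new $b_l$ to the old one. Consequently
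$$x_l''\equiv\sum_jx^{v_{l,j}+w-e_l}\pmod{T^{(l)}[x_l]},$$
where $w$ is independent of $j$ and $w_l=0$. The sum is a scalar multiple of $x^wx_l'$. Thus $x_l''\in A^{(l)}$, and Lemma 3.1(b) gives $x_l''\in A$.

The new $\bar P_l$ is irreducible and lies in the new prime $\mathfrak p_l$, which has height one. So it generates that prime. The mutated seed is regular.

*Step 4.* By Lemma 3.1(c), $A$ lies in the upper cluster algebra. Conversely, the reduction of an element of that algebra can have poles only along the mutable divisors $\bar x_k=0$ of the initial seed. The seed mutated at $k$ excludes such a pole. So the reduction lies in $A_0$, and we compare dimensions of graded components. ∎

## 4. Main results: the classical case

### 4.1. Pairs of rectangular matrices

In this subsection $X,Y:V=\mathbb C^m\to W=\mathbb C^{m-1}$. Let $e_j$ be the standard basis of $V$, and let $\eta_i$ be the coordinates on $W$. Write $\Delta_a$ for the leading principal minor of size $a$.

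Starting with $\omega_0=1$, define polynomial covariants $\theta_r\in\Lambda^rV^*$ and $\omega_p\in\Lambda^pW$ in the order $\theta_{m-1},\omega_1,\theta_{m-2},\dots,\theta_1,\omega_{m-1}$ by
$$\begin{aligned}\theta_r(v_1,\dots,v_r)&=\omega_{m-1-r}\wedge Xv_1\wedge\dots\wedge Xv_r,\\ \omega_p(\zeta_1,\dots,\zeta_p)&=\zeta_1Y\wedge\dots\wedge\zeta_pY\wedge\theta_{m-p}.\end{aligned}\tag{4.1}$$
Top exterior powers are identified with $\mathbb C$. The degrees are $\deg\omega_p=pm$ and $\deg\theta_r=(m-r)(m-1)$.

By Kronecker's classification, the pairs
$$X=P\,(0\,|\,I)\,Q,\qquad Y=P\,(I\,|\,0)\,Q,\qquad(P,Q)\in GL_{m-1}\times GL_m,\tag{4.2}$$
are dense. Evaluate (4.1) at $P=Q=1$ and use equivariance. Up to powers of $\det P$ and $\det Q$, we find that $\omega_p$ is the wedge of the first $p$ columns of $P$, and $\theta_r$ is the wedge of the last $r$ rows of $Q$. In particular, $\omega$ and $\theta$ are *decorated flags*, that is, nested sequences of decomposable elements.

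For a type $(\kappa,\mu)$ of $GL_{m-1}\times GL_m$, put
$$\delta(\kappa,\mu)=\sum_jj\kappa_j-\sum_j(m-j)\mu_j.$$
This function is additive, and it increases strictly when a positive root is subtracted. Call a simple submodule *extremal* if it is homogeneous in $Y$ of degree $\delta$ of its type.

**Lemma 4.1.** *Each type has finite multiplicity among rational functions that are regular on the set (4.2). It occurs only in $Y$-degrees $\ge\delta$, and at most once in degree $\delta$. The coordinates of each $\omega_p$, and those of each $\theta_r$, span extremal submodules.*

*Proof.* Apply the Peter–Weyl theorem to $GL_{m-1}\times GL_m$. Scaling $Y$ by $z$ is induced by
$$P\mapsto P\operatorname{diag}(z,\dots,z^{m-1}),\qquad Q\mapsto\operatorname{diag}(1,z^{-1},\dots,z^{1-m})\,Q.$$
On the multiplicity space of $(\kappa,\mu)$, the least exponent of $z$ is $\delta(\kappa,\mu)$. It occurs on a single extreme weight vector, which corresponds to the first columns of $P$ and the last rows of $Q$. ∎

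With the convention $\theta_0=1$, set
$$\begin{aligned}\varphi_{p,a}&=(\omega_p\wedge Xe_1\wedge\dots\wedge Xe_a)(\eta_1,\dots,\eta_{p+a}),\\ \psi_{r,b}&=(\eta_1Y\wedge\dots\wedge\eta_bY\wedge\theta_r)(e_1,\dots,e_{r+b}).\end{aligned}$$
Then $\varphi_{0,a}=\Delta_a(X)$, $\psi_{0,b}=\Delta_b(Y)$, $\psi_{r,0}=\varphi_{m-1-r,r}$ and $\psi_{m-b,b}=\varphi_{b,0}$. The *inner variables* are the $(m-1)^2$ polynomials
$$\varphi_{p,a}\ \ (p\ge1,\ a\ge0,\ p+a<m),\qquad\psi_{r,b}\ \ (r,b\ge1,\ r+b<m).$$
They are highest vectors for both rows and columns. Put $\Phi=\varphi_{m-1,0}$.

**Lemma 4.2.** *(a) The inner variables are irreducible.*

*(b) Suppose that the inner variables and all $\Delta_a(X)$, $\Delta_b(Y)$ are nonzero. Then their values, together with $X$, determine $Y$.*

*Proof.* (a) A semi-invariant of $GL_{m-1}\times GL_m$ has degree divisible by $m$ and by $m-1$. The semi-invariant $\Phi$ has degree $m(m-1)$, so it is irreducible.

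Every other inner variable has smaller degree. It therefore has no nonconstant factor which is a unit on the group in (4.2), and it suffices to prove irreducibility on that group. There, up to a unit, the Cauchy–Binet formula expresses it either as a single minor, or as a sum of at least two products of a minor of $P$ and a minor of $Q$. In the second case, the sum transforms by the determinant under operations on the rows of $P$ that it involves, and likewise for the columns of $Q$. A nontrivial factorization would thus have the form $f(P)f'(Q)$. This is impossible, since the minors on each side are linearly independent.

(b) Recall that a decorated flag $F$ is determined by its Plücker coordinates on consecutive index sets, provided these are nonzero. More generally, let $E$ be a decorated flag with nonzero leading coordinates. After a lower triangular change of basis, the same fact shows that $F$ is determined by the leading coordinates of the $F_p\wedge E_a$, if these are nonzero.

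Take $E_a=Xe_1\wedge\dots\wedge Xe_a$. Then the $\varphi_{p,a}$ determine $\omega$, and (4.1) determines $\theta$. Next take $E=\theta$. The $\psi_{r,b}$ determine the decorated flag of rows of $Y$. So two solutions differ by $Y\mapsto NY$ with $N$ lower unitriangular. By the second formula in (4.1), $N$ fixes $\omega$. Since all $\varphi_{p,0}\ne0$, this forces $N=1$. ∎

### 4.2. A torus chart

Let $\check X^{(s)}$ consist of the first $m-1$ rows of $X^{(s)}$. Let $B_0\subset A_0$ be generated by the entries of $X^{(1)},\check X^{(2)},\dots,\check X^{(n)}$. Write $\det(X^{(s)}+zX^{(s+1)})=\sum_jc^{(s)}_jz^j$. Our *initial variables* are:

- **(i)** the minors of $X^{(1)}$ on consecutive rows and initial columns;
- **(ii)** the $\Delta_a(X^{(s)})$ with $a<m$ and $s\ge2$;
- **(iii)** the minors of $X^{(n)}$ on initial rows and consecutive columns, avoiding column $1$;
- **(iv)** the inner variables of the pairs $(\check X^{(s)},\check X^{(s+1)})$, which include $\Phi^{(s)}$;
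- **(v)** the $c_j^{(s)}$ with $1\le j\le m$ and $s<n$.

The families (i)–(iv) lie in $B_0$. They have $m^2+(n-1)m(m-1)=\dim B_0$ members, indexed by a set $I_B$.

Note that $c_0^{(1)}=\det X^{(1)}$ belongs to (i), and that $c_0^{(s+1)}=c_m^{(s)}$. We refer to (v) together with $c_0^{(1)}$ as *the $c$'s*. They are irreducible, being invariants of $SL_m\times SL_m$ of degree $m$. No other initial variable is invariant under this group.

**Proposition 4.3.** *Inverting (i)–(iv) turns $B_0$ into the Laurent polynomial ring in these variables. Inverting all $\Phi^{(s)}$ turns $A_0$ into the polynomial ring in the variables (v) over the corresponding localization of $B_0$.*

*Proof.* Consider two points of $\operatorname{Spec}B_0$ at which (i)–(iv) have the same nonzero values. By (i), their matrices $X^{(1)}$ differ by right multiplication by an upper unitriangular matrix $u$. Simultaneous right multiplication by $u$ preserves (i), (ii) and (iv). So Lemma 4.2(b) shows inductively that all the $\check X^{(s)}$ differ by $u$. By (ii) and (iii), $u$ fixes the decorated flag of rows of $\check X^{(n)}$. Hence $u=1$.

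The map to the torus is therefore injective. Since the dimensions agree, it is an open immersion. Its image is affine, so the complement is the zero set of a Laurent polynomial $h$. This $h$ is a unit of the localization of $B_0$. The variables are irreducible, so $h$ is a monomial and the complement is empty.

For the second assertion, let $\sum_{j=0}^{m-1}u_jz^j$ be the vector of signed maximal minors of $\check X^{(s)}+z\check X^{(s+1)}$, and put $u_m=0$. If $\mathbf x,\mathbf y$ are the last rows of $X^{(s)},X^{(s+1)}$, then
$$c_j^{(s)}=\mathbf x\,u_j+\mathbf y\,u_{j-1},\qquad1\le j\le m.\tag{4.3}$$
The determinant of $(u_0,\dots,u_{m-1})$ is a semi-invariant of degree $m(m-1)$, nonzero on the set (4.2). So it is a nonzero multiple of $\Phi^{(s)}$, and (4.3) can be solved for $\mathbf y$. ∎

### 4.3. The long exchange polynomial

We omit the superscript $(s)$.

**Lemma 4.4.** *The variable $\Phi$ divides*
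$$\sum_{j=0}^m(-1)^jc_j\,\psi_{1,m-2}^{\,j}\,\bigl(\varphi_{m-2,0}\,\Delta_{m-1}(X^{(s+1)})\bigr)^{m-j}.\tag{4.4}$$

*Proof.* Write $X=\check X^{(s)}$ and $Y=\check X^{(s+1)}$, and take a general point of $\Phi=0$. Let $\zeta\in W^*$ be the covector $w\mapsto\omega_{m-2}\wedge w$, so that $\theta_1=\zeta X$. Since $\omega_{m-1}=0$ and $Y$ has full rank, (4.1) gives $\theta_1=\zeta'Y$ for some $\zeta'\in W^*$.

If $m\ge3$, then $\theta_1\wedge\theta_2=0$, so by (4.1) $\zeta'$ annihilates the hyperplane $\omega_{m-2}$. Thus $\zeta'=z\zeta$ for some $z$; this is automatic if $m=2$. It follows that $\zeta(X-zY)=0$, and so $\det(X^{(s)}-zX^{(s+1)})=0$.

Substituting $\theta_1=z\zeta Y$ in the definition of $\psi$ gives $\psi_{1,m-2}=z\,\varphi_{m-2,0}\,\Delta_{m-1}(Y)$. So (4.4) vanishes at our point. ∎

## 5. Main results: the quantum case

### 5.1. Quantum variables

We lift (i)–(iii) to quantum minors and use the following standard fact [GLS1, GY].

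> **(S)** The quantum minors on consecutive rows and consecutive columns that meet the first row or the first column $q$-commute. They generate a quantum torus containing $\mathcal O_q(\mathrm{Mat}_m)$.

We lift $c_j^{(s)}$ to an element of the same weight spanning a one-dimensional submodule of $A_{\ge s}\cap A_{\le s+1}$. Every generator of $A$ lies in $A_{\le s}$ or in $A_{\ge s+1}$. For a module of type $(\det,\det)$ the row and column braidings cancel. So this lift is central, by Lemma 2.2.

Now fix $s$, and let $\check A$ be generated by $X=\check X^{(s)}$ and $Y=\check X^{(s+1)}$. It has the classical character, so the multiplicity bounds of Lemma 4.1 hold in $\check A$. The product of two extremal submodules is nonzero, and its $Y$-degree excludes every type except the sum of the two types. Hence
$$\text{if }E,E'\text{ are extremal, then }EE'=E'E\text{ is simple and extremal.}\tag{5.1}$$

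Let $\Omega_p,\Theta_r\subset\check A$ be the extremal submodules with the types of $\omega_p,\theta_r$. Let $\Lambda^aX$ be the span of the quantum minors of size $a$. The module $\Omega_p\otimes\Lambda^aX$ is multiplicity free, and the reduction of $\Omega_p\,\Lambda^aX$ contains $\varphi_{p,a}$. So this product has a unique simple submodule $M_{p,a}$ of the type of $\varphi_{p,a}$. Its highest vector, suitably scaled, is our lift of $\varphi_{p,a}$. We lift $\psi_{r,b}$ in the same way inside $\Theta_r\,\Lambda^bY$. All these lifts are defined over $\mathbb C(q)$, and we keep the same names for them.

The *row module* and *column module* of a vector are the modules it generates under the two actions separately. For inner variables, the row action is that of $U_q(\mathfrak{gl}_{m-1})$.

**Lemma 5.1.** *All initial variables $q$-commute. Each inner variable $q$-commutes with all weight vectors of its row module and of its column module.*

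*Proof.* By Lemma 2.1 it suffices to prove commutation up to scalars.

*Two $\varphi$'s of the same pair.* Ignore twists by determinants, and write $\langle a,a'\rangle$ for the partition with two columns of lengths $a,a'$. By Lemma 2.2 and (5.1), both $M_{p,a}M_{p',a'}$ and $M_{p',a'}M_{p,a}$ lie in $\Omega_p\Omega_{p'}C$. Here $C$ is the degree $a+a'$ part of the algebra generated by $X$.

The module $\Omega_p\Omega_{p'}$ is simple, with row type $\langle p,p'\rangle$ and one-dimensional column type. The module $C$ is a multiplicity-free sum of types $(\mu,\mu)$. So the multiplicity of $(\kappa,\mu)$ in $\Omega_p\Omega_{p'}C$ is at most the Littlewood–Richardson coefficient $c^\kappa_{\langle p,p'\rangle,\mu}$. For two-column shapes, transposition identifies this with a Clebsch–Gordan coefficient for $GL_2$, which is at most $1$. The two products of $\varphi_{p,a}$ and $\varphi_{p',a'}$ are highest vectors of the same type. Hence they are proportional.

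*Row and column modules.* If $p=p'$, the coefficient vanishes unless $\kappa$ is obtained by adding $p$ to both columns of $\mu$. So a constituent of $M_{p,a}^2$ has row type $\langle p+a,p+a\rangle$ exactly when it has column type $\langle a,a\rangle$.

Consequently, if $L$ is the row or column module of $\varphi_{p,a}$, then multiplication $L\otimes L\to A$ factors through the Cartan component. The braiding acts on that component by a scalar. For a weight vector $f\in L$, the braiding or its inverse takes $\varphi_{p,a}\otimes f$ to a multiple of $f\otimes\varphi_{p,a}$. Thus $f$ and $\varphi_{p,a}$ commute up to a scalar.

Both arguments apply to the $\psi$'s, with rows and columns exchanged.

*A $\varphi$ and a $\psi$ of the same pair.* The module $\Omega_p\otimes\Theta_r$ is simple, so $(\Omega_p,\Theta_r)$ is braided by (5.1) and Schur's lemma. The pairs $(\Omega_p,\Lambda^bY)$, $(\Lambda^aX,\Theta_r)$ and $(\Lambda^aX,\Lambda^bY)$ are braided by Lemma 2.2. Hence $(\Omega_p\Lambda^aX,\Theta_r\Lambda^bY)$ is braided, and Lemma 2.2 applies to $\varphi_{p,a}$ and $\psi_{r,b}$.

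*All other cases.* Two minors of the same matrix $q$-commute by (S), and the $c$'s are central. In each remaining case, one variable is column-highest and lies in some $A_{\le t}$, while the other is row-highest and lies in $A_{\ge t}$. Lemma 2.2 applies. ∎

Denote the initial variables by $x_i$, $i\in I$. By Proposition 4.3 their reductions are birational coordinates. So if $v$ has weight zero and lies in the radical of $\lambda$, then $\bar x^v$ is an $H$-invariant Casimir. It is algebraic over the $c$'s by Lemma 2.4, and so
$$v\text{ is supported on the }c\text{'s.}\quad\text{If also }v\in\mathbb Z^{I_B},\text{ then }v=0.\tag{5.2}$$
The last assertion holds because the only $c$ indexed by $I_B$ is $\det X^{(1)}$, whose weight is nonzero.

### 5.2. The Laurent property

Let $B\subset A$ be generated by $X^{(1)},\check X^{(2)},\dots,\check X^{(n)}$. By (1.1) it is spanned by ordered monomials in these generators, and its reduction is $B_0$.

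Call $a\in\operatorname{Fr}A$ *$f$-finite* if the elements $f^raf^{-r}$, $r\ge0$, span a finite-dimensional space. The $f$-finite elements form a subalgebra containing $f^{\pm1}$.

**Lemma 5.2.** *Every element of $B$ is $x_i$-finite, for each $i\in I_B$.*

*Proof.* Let $f=x_i$. Its row and column modules consist of $f$-finite elements, by (S) or by Lemma 5.1.

Suppose that $f\in A_{\ge s}$ is row-highest, and let $g$ be an entry of $X^{(t)}$ with $t\le s$. Then (2.1) gives
$$fgf^{-1}=\gamma g+\sum g''f''f^{-1}.$$
The $g''$ are multiples of entries to the left of $g$, and the $f''$ lie in the column module of $f$. By induction on the column, $g$ is $f$-finite.

Symmetrically, if $f\in A_{\le s}$ is column-highest, then the entries of $\check X^{(t)}$ with $t\ge s$ are $f$-finite. Here the induction is on the row, and for an inner variable it involves only the row module for $\mathfrak{gl}_{m-1}$.

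Together with (S), these two statements cover all generators of $B$ for each of the families (i)–(iv). ∎

**Proposition 5.3.** *The initial variables form a chart of $A$, and $B$ lies in the quantum torus generated by the $x_i$ with $i\in I_B$.*

*Proof.* Let $b\in B$ be homogeneous, with coefficients in $\mathbb C[q]_{(q-1)}$. By Proposition 4.3, there is a monomial $x^u$ such that $bx^u$ is congruent modulo $\hbar$ to a polynomial in the $x_i$, $i\in I_B$. Iterating, we expand $b$ as an $\hbar$-adically convergent series $\sum b_vx^v$, over vectors $v\in\mathbb Z^{I_B}$ of a single weight.

By Lemma 5.2, $b$ is killed by a nonzero polynomial in conjugation by $x_i$. So each function $\lambda(e_i,v)$, $i\in I_B$, takes finitely many values on the support of the series. These values and the weight determine $v$, by (5.2). Hence the series is finite, which proves the assertion about $B$.

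It remains to treat the last rows $\mathbf x,\mathbf y$ of $X^{(s)},X^{(s+1)}$. Let $\mathcal M$ be the part of $A_{\ge s}\cap A_{\le s+1}$ of degree one in these rows. Put
$$\mathcal M'=\sum_j\check A\,\mathbf x_j+\sum_{j=1}^m\check A\,c_j^{(s)}\subset\mathcal M.$$

By (4.3), the classical versions of $\mathcal M$ and $\mathcal M'$ become equal after inverting $\Phi$. The isotypic components of this localization are finite-dimensional, by Lemma 4.1. So for large $r$, the two classical modules have the same isotypic component of the type of $\Phi^r\mathbf y$.

The reduction of $\mathcal M'$ contains its classical version, and $\mathcal M$ has the classical character. Hence the two quantum components coincide as well, and $\Phi^r\mathbf y_j\in\mathcal M'$. Induction on $s$ gives $A\subset T$. ∎

### 5.3. Proof of Theorem 1.1

We extend the chart to a regular seed, declaring $i$ frozen when $\mathfrak p_i=0$. By Proposition 4.3, the variables (v) are frozen.

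In general, $\mathfrak p_i$ is graded by weights and is stable under the derivations $\bar x_j^{-1}\{\bar x_j,\cdot\}$ for $j\ne i$. It is therefore generated by polynomials in the monomials of the lattice
$$\Gamma_i=\{v: v_i=0,\ \operatorname{wt}v=0,\ \lambda(v,e_j)=0\text{ for all }j\ne i\}.$$

**Binomial relations.** Let $k\in I_B$, with $x_k$ not one of the $\Phi^{(s)}$. By Proposition 4.3, $\mathfrak p_k$ is generated by polynomials in the monomials of $\Gamma_k\cap\mathbb Z^{I_B}$. By (5.2), $\lambda(\cdot,e_k)$ is injective on this lattice, so its rank is at most one. If $x_k=\det X^{(1)}$, the rank is zero and $k$ is frozen.

Suppose that $\mathfrak p_k\ne0$. Then the lattice has a generator $b_k$ with $\lambda(b_k,e_k)>0$, and $b_k$ is primitive. Put $y=x^{b_k}$ and $v_0=[-b_k]_+$. Being prime, $\mathfrak p_k$ equals $(1+\gamma\bar y)$ for some $\gamma\in\mathbb C^\times$.

Lift $(1+\gamma\bar y)\bar x^{v_0-e_k}\in B_0$ to a homogeneous element of $B$, and take the corresponding $k$-eigencomponent. By Lemma 3.1(a) and Proposition 5.3, we obtain
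$$f(y)\,x^{v_0-e_k}\in A^{(k)},\qquad f\in\mathcal O[y^{\pm1}],\quad\bar f=1+\gamma\bar y.$$
Since $\mathbb K$ is algebraically closed, $f=f_2f_1$ with $f_1$ linear, $\bar f_1=\bar f$ and $\bar f_2=1$.

We claim that the factor $f_2$ can be removed. Multiply $f_2(y)$ and $f_1(y)x^{v_0}$ by suitable monomials in the $x_j$, $j\ne k$. This gives $h,g\in A_{\mathcal O}$ with $hg\in Ax_k$ and $\bar h$ a monomial in these variables. The module $A_{\mathcal O}/A_{\mathcal O}x_k$ is free of finite rank in each degree. Its reduction is the domain $A_0/(\bar x_k)$, in which $\bar h\ne0$. So $h$ acts injectively on this module, and $g\in Ax_k$.

Thus $f_1(y)x^{v_0-e_k}\in A^{(k)}$. This element clearly lies in every other $A^{(i)}$, so it lies in $A$. It has the form
$$\gamma_0x^{v_0-e_k}+\gamma_1x^{v_0+b_k-e_k},\qquad\gamma_0,\gamma_1\in\mathcal O^\times.$$

**Long relations.** Let $x_k=\Phi^{(s)}$, and let $v_0,\dots,v_m$ be the exponent vectors of the terms of (4.4). By (5.2), the kernel of $\lambda(\cdot,e_k)$ on $\Gamma_k$ is supported on the $c$'s. No nonzero polynomial in the $c$'s is divisible by $\Phi^{(s)}$, since its factors are invariant under $SL_m\times SL_m$. Hence $\mathfrak p_k$ has height at most one. It is therefore generated by the irreducible polynomial (4.4).

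It follows that $v_j-v_0\in\Gamma_k$. Put $b_k=v_m-v_0$. Then $\lambda(b_k,e_k)\ne0$ by (5.2). We reverse the order of the terms if necessary to make this number positive.

Lift the quotient of (4.4) by $\Phi^{(s)}$ to a homogeneous element of $A$, and take the corresponding $k$-eigencomponent. By Lemma 3.1(c), it is polynomial in the $c$'s. Modulo the $c$'s, the lattice $\Gamma_k$ is generated by the exponent vector of $\psi_{1,m-2}/(\varphi_{m-2,0}\Delta_{m-1}(X^{(s+1)}))$. So each term of the eigencomponent is, up to a scalar, of the form
$$\Phi^{-1}\,\psi_{1,m-2}^{\,j}\,(\varphi_{m-2,0}\Delta_{m-1})^{m-j}\,c,\qquad j\in\mathbb Z,$$
where $c$ is a monomial in the $c$'s with nonnegative exponents. By homogeneity, $c$ has degree $m-j$ in $X^{(s)}$, degree $j$ in $X^{(s+1)}$ and degree zero in the other matrices. This forces $0\le j\le m$ and $c=c_j^{(s)}$.

The eigencomponent is therefore $\sum_j\gamma_jx^{v_j-e_k}$ with $\gamma_j\in\mathcal O^\times$. It lies in $A$ by Lemma 3.1(b).

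**Normalization.** In each relation, divide by $\gamma_0$. The $b_k$ are linearly independent, so we can rescale the variables by units of $\mathcal O$ to make all last coefficients equal to $1$. The variables $c_j^{(s)}$ with $0<j<m$ occur in no $b_k$, and each occurs in only one term of one relation. Rescaling them makes the remaining coefficients equal to $1$.

We have obtained a regular seed. Proposition 3.2 proves parts (a) and (c).

**Frozen variables.** By Lemma 3.1(c) and (3.2), a variable is frozen exactly when its reduction generates a Poisson ideal. This holds for the $c$'s. By (2.1), it also holds for the lower left corner minors of $X^{(1)}$ and the upper right corner minors of $X^{(n)}$. The other minors in (i) and (iii) do not generate Poisson ideals even in $\mathbb C[\mathrm{Mat}_m]$.

Finally, let $f$ belong to (ii) or (iv). By (2.1), modulo $f$ the bracket $\{f,X^{(1)}_{ij}\}$ is a nonzero constant times $\sum_{j'<j}X^{(1)}_{ij'}F_{j'j}f$, where the $F_{j'j}$ are the column lowering operators. If $(f)$ is a Poisson ideal, then Cramer's rule shows that $f$ divides every $F_{j'j}f$. Comparing degrees and weights gives $F_{j'j}f=0$. The same argument with $X^{(n)}$ applies to rows. So $f$ would be invariant under $SL_m\times SL_m$, which is false. This proves (b). ∎

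### 5.4. Proof of Theorem 1.2

**Lemma 5.4.** *Let $D$ be the skew field of fractions of a quantization with Poisson function field $K$. Suppose that $D$ is $\mathbb K$-isomorphic to the skew field of a quantum torus whose parameters are rational powers of $q$. Then $K$ is purely transcendental over its field of Casimirs. The same conclusion holds if $K$ has log-canonical birational coordinates.*

*Proof.* The radical of the skew form is a direct summand of the lattice of monomials. Adjoin its monomials to the central ground field $Z$. We may then assume that $D$ is generated over $Z$ by elements with $x_ix_j=q^{\lambda_{ij}}x_jx_i$, where $(\lambda_{ij})$ is nondegenerate.

Rescale so that $\nu(x_i)=0$. Then $\{\bar x_i,\bar x_j\}=\lambda_{ij}\bar x_i\bar x_j$, and the residue field $\bar Z$ of $Z$ consists of Casimirs. The monomials $\bar x^v$ have distinct joint eigenvalues under the $\bar Z$-linear derivations $\bar x_i^{-1}\{\bar x_i,\cdot\}$. So they are linearly independent over $\bar Z$.

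It follows that $\nu(\sum z_vx^v)=\min\nu(z_v)$ for $z_v\in Z$. Every element of $D$ is a quotient of two such sums, so $K=\bar Z(\bar x_1,\dots,\bar x_N)$. By nondegeneracy, $\bar Z$ is the whole field of Casimirs. For the last assertion, split off the radical in the same way. ∎

The twisted power $\mathcal O_q(G)^{\otimes n}$ quantizes $G^n$ with the Poisson structure of §2.3. If Theorem 1.2 fails, Lemma 5.4 shows that $K=\mathbb C(G^n)$ is purely transcendental over its Casimir field $\mathcal Z$.

We claim that $\mathcal Z$ is purely transcendental over $\mathsf F$. We have $K=K^H(t_1,\dots,t_r)$, where the $t_i$ are eigenfunctions of $H$. Write $z\in\mathcal Z$ as a quotient of coprime Laurent polynomials in the $t_i$. The rational function $h\mapsto h\cdot z$ on $H$ takes values in $\mathcal Z$ at all points of $H(\mathbb C)$, so it is defined over $\mathcal Z$. Thus all ratios of homogeneous components of the numerator and denominator of $z$ lie in $\mathcal Z$. Hence $\mathcal Z$ is generated by eigenfunctions of $H$. Lifting a basis of their lattice of weights gives a transcendence basis generating $\mathcal Z$ over $\mathcal Z^H$. By Lemma 2.4, $\mathcal Z^H=\mathsf F$, which proves the claim.

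So $K$ is purely transcendental over $\mathsf F$. Use the coordinates $g_1$ and $g_s^{-1}g_{s+1}$ on $G^n$, and specialize the conjugacy classes of the latter, for $s\ge2$, to general fixed values. The group $G$ and its regular semisimple classes are rational varieties over $\mathbb C$. We conclude that $\mathbb C(G)$ is stably rational over $\mathbb C(G)^G$. This contradicts Theorem 1.4. ∎

### 5.5. Proof of Theorem 1.3

Let $\mathsf P$ be the weight lattice and $\mathsf M$ the lattice defining $U_q(\mathfrak g)$. Put $\mathsf F=\mathbb C(G)^G$. We use three known facts [DK, DKP, DP].

- The algebra $U_q(\mathfrak g)$ has a filtration whose associated graded algebra is a localized skew polynomial ring with parameters in $q^{\mathbb Z}$.
- For $\mathsf M=\mathsf P$, it quantizes the dual Poisson group $G^*\cong U_-\times H\times U_+$. The symplectic leaves of $G^*$ are the connected components of the preimages of conjugacy classes under $(u_-,t,u_+)\mapsto u_-t^2u_+$.
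- For general $\mathsf M$, the Poisson function field $K_{\mathsf M}$ is the subfield of $\mathbb C(G^*)$ generated by $\mathbb C(U_-\times U_+)$ and the characters $t^\mu$, $\mu\in\mathsf M$.

Suppose that $U_q(\mathfrak g)$ has the skew field of a quantum torus. By the first fact and comparison of leading monomials, the parameters of that torus are powers of $q$. So $K_{\mathsf M}$ is purely transcendental over its Casimir field, by Lemma 5.4.

To compare $K_{\mathsf M}$ with $\mathbb C(G)$, let $\Delta_i$ now denote the fundamental principal minors on $G$. Thus $\Delta_i(u_-t^2u_+)=t^{2\varpi_i}$. Conjugation by the root subgroup of the simple root $\alpha_i$ preserves $\mathsf F$ and every $\Delta_j$ with $j\ne i$. It changes $\Delta_i$ by a linear function of the parameter. The slope is the minor $\Delta_{s_i\varpi_i,\varpi_i}$, up to sign. This minor is preserved by that conjugation and is generically nonzero on every set $U_-tU_+$.

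We can therefore make $\Delta_1,\dots,\Delta_r$ equal to $1$, one after another, by uniquely determined conjugations, as in [EG]. Each step can be reversed when the original value of $\Delta_i$ is given. This yields a subfield $K_0\supset\mathsf F$ such that
$$\mathbb C(G)=K_0(\Delta_1,\dots,\Delta_r),$$
with the $\Delta_i$ algebraically independent over $K_0$. Consequently, for every lattice $\mathsf M'$ with $2\mathsf P\subset\mathsf M'\subset\mathsf P$, the field $K_{\mathsf M'}=K_0(t^\mu:\mu\in\mathsf M')$ is purely transcendental over $K_0$. In particular, $\mathsf F$ is algebraically closed in $K_{\mathsf P}$. By the description of the leaves, the Casimir field of $K_{\mathsf M}$ is $K_{\mathsf M}\cap\mathsf F$.

Take $\mathsf M'=\mathsf M+2\mathsf P$. The extension $K_{\mathsf M'}/K_{\mathsf M}$ is Galois, and its group is a subgroup of the centre of $G$, acting on $G$ by multiplication. This action is faithful on $\mathsf F$. Therefore
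$$K_{\mathsf M'}=K_{\mathsf M}\otimes_{K_{\mathsf M}\cap\mathsf F}\mathsf F,$$
which is purely transcendental over $\mathsf F$. So $K_0$ is stably rational over $\mathsf F$, and hence so is $\mathbb C(G)$. This contradicts Theorem 1.4. ∎

## 6. An example

Let $m=n=2$, and write $X^{(1)}=(x_{ij})$ and $X^{(2)}=(y_{ij})$. Up to scalars, the mutable variables are
$$x_{11},\qquad y_{11},\qquad\Phi=x_{11}y_{12}-q\,x_{12}y_{11}.$$
The frozen variables are $x_{21}$, $y_{12}$ and the central elements $c_0,c_1,c_2$. At $q=1$, before signs are normalized, the exchange relations are
$$\begin{aligned}x_{11}\,(x_{21}y_{12}-x_{22}y_{11})&=x_{21}\Phi-c_0y_{11},\\ y_{11}\,x_{12}&=x_{11}y_{12}-\Phi,\\ \Phi\,(x_{21}y_{11}-x_{11}y_{21})&=c_0y_{11}^2-c_1x_{11}y_{11}+c_2x_{11}^2.\end{aligned}$$
The last one is the relation of Lemma 4.4.

## References

[AD] J. Alev, F. Dumas, *Sur le corps des fractions de certaines algèbres quantiques*, J. Algebra 170 (1994).

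[BCDX] L. Bai, X. Chen, M. Ding, F. Xu, *A quantum analog of generalized cluster algebras*, Algebr. Represent. Theory 21 (2018).

[BFZ] A. Berenstein, S. Fomin, A. Zelevinsky, *Cluster algebras III: upper bounds and double Bruhat cells*, Duke Math. J. 126 (2005).

[BGL] A. Berenstein, J. Greenstein, J.-R. Li, *Monomial bialgebras*, arXiv:2602.02342.

[BZ] A. Berenstein, A. Zelevinsky, *Quantum cluster algebras*, Adv. Math. 195 (2005).

[ChS] L. Chekhov, M. Shapiro, *Teichmüller spaces of Riemann surfaces with orbifold points of arbitrary order and cluster variables*, Int. Math. Res. Not. (2014).

[CKPR] J.-L. Colliot-Thélène, B. Kunyavskiĭ, V. Popov, Z. Reichstein, *Is the function field of a reductive Lie algebra purely transcendental over the field of invariants for the adjoint action?*, Compos. Math. 147 (2011).

[DK] C. De Concini, V. Kac, *Representations of quantum groups at roots of 1*, Progr. Math. 92, Birkhäuser, 1990.

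[DKP] C. De Concini, V. Kac, C. Procesi, *Quantum coadjoint action*, J. Amer. Math. Soc. 5 (1992).

[DP] C. De Concini, C. Procesi, *Quantum groups*, Lecture Notes in Math. 1565, Springer, 1993.

[EG] E. Ellers, N. Gordeev, *Gauss decomposition with prescribed semisimple part in classical Chevalley groups*, Comm. Algebra 22 (1994).

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[FH] V. Futorny, J. Hartwig, *Solution of a q-difference Noether problem and the quantum Gelfand–Kirillov conjecture for $\mathfrak{gl}_N$*, Math. Z. 276 (2014).

[FM] F. Fauquant-Millet, *Quantification de la localisation de Dixmier de $U(\mathfrak{sl}_{n+1}(\mathbb C))$*, J. Algebra 218 (1999).

[GHK] M. Gross, P. Hacking, S. Keel, *Birational geometry of cluster algebras*, Algebr. Geom. 2 (2015).

[GLS1] C. Geiss, B. Leclerc, J. Schröer, *Cluster structures on quantum coordinate rings*, Selecta Math. 19 (2013).

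[GLS2] C. Geiss, B. Leclerc, J. Schröer, *Quantum cluster algebras and their specializations*, J. Algebra 558 (2020).

[GS] A. Goncharov, L. Shen, *Quantum geometry of moduli spaces of local systems and representation theory*, arXiv:1904.10491.

[GSV1] M. Gekhtman, M. Shapiro, A. Vainshtein, *Drinfeld double of $GL_n$ and generalized cluster structures*, Proc. London Math. Soc. 116 (2018).

[GSV2] M. Gekhtman, M. Shapiro, A. Vainshtein, *Generalized cluster structures related to the Drinfeld double of $GL_n$*, J. London Math. Soc. 105 (2022).

[GY] K. Goodearl, M. Yakimov, *Quantum cluster algebra structures on quantum nilpotent algebras*, Mem. Amer. Math. Soc. 247 (2017).

[LM] J.-H. Lu, V. Mouquin, *Mixed product Poisson structures associated to Poisson Lie groups and Lie bialgebras*, Int. Math. Res. Not. (2017).

[P] A. Premet, *Modular Lie algebras and the Gelfand–Kirillov conjecture*, Invent. Math. 181 (2010).

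[SS] G. Schrader, A. Shapiro, *A cluster realization of $U_q(\mathfrak{sl}_n)$ from quantum character varieties*, Invent. Math. 216 (2019).
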